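\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wh}{\widehat}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sm}{\smallsetminus}

\title{Detecting JSJ decompositions of hyperbolic groups in finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the JSJ decomposition of a one-ended, hyperbolic, virtually special group is visible in its finite quotients. Any isomorphism between the profinite completions of two such groups matches the graphs of their JSJ decompositions, the types of the vertices, and the completions of the vertex and edge groups. In particular, splitting over a two-ended subgroup is a profinite invariant in this class and, in the absence of torsion, so is finiteness of the outer automorphism group. The main step is a fixed-point theorem for the completions of rigid groups acting on profinite trees.
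\end{abstract}

To compare two one-ended hyperbolic groups, one normally begins by cutting each of them along its JSJ decomposition \cite{Sela,Bow98}. This canonical graph of groups records all splittings over two-ended subgroups, and reduces many questions to the cases of surfaces and of rigid groups.

Is this first step still available if the groups are only known to have the same finite quotients? For 3-manifolds and their torus decompositions the answer is yes, by work of Wilton--Zalesskii \cite{WZ17,WZ19} and Wilkes \cite{Wilkes}, and Xu has recently shown that hyperbolic 3-manifolds are distinguished from one another by their finite quotients \cite{Xu}. Much less is known about hyperbolic groups. Bridson, Conder and Reid treated Fuchsian groups \cite{BCR}, Wilton recognized free and surface groups among limit groups \cite{Wil18,Wil21}, and Jaikin-Zapirain, Souza and Zalesskii have studied the detection of free products and free factors \cite{JSZ}. To our knowledge it has remained open whether a hyperbolic, virtually special group that splits over $\Z$ can have the same profinite completion as one that does not. Among arbitrary residually finite groups, the existence of a splitting is not a profinite invariant \cite{CLRS}.

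Our first theorem recovers the whole decomposition.

\begin{letterthm}\label{thm: A}
Let $G$ and $H$ be hyperbolic, virtually special groups, with $G$ one-ended, and let $\Phi:\wh G\to\wh H$ be an isomorphism. Then $H$ is one-ended, and there is a $\Phi$-equivariant isomorphism between the profinite JSJ trees of $G$ and $H$ that preserves the elementary, Fuchsian and rigid vertices. In particular, the two JSJ decompositions have isomorphic underlying graphs, and $\Phi$ identifies the completions of corresponding vertex and edge groups, up to conjugacy.
\end{letterthm}

By Agol's theorem \cite{Agol}, this applies to all cubulated hyperbolic groups. Examples include $C'(1/6)$ groups, one-relator groups with torsion and hyperbolic Coxeter groups. The existence of a splitting also has an intrinsic description.

\begin{letterthm}\label{thm: B}
Let $G$ be one-ended, hyperbolic and virtually special, and not virtually a surface group. Then $G$ splits over a two-ended subgroup if and only if some open subgroup of $\wh G$ acts on a profinite tree with procyclic edge stabilizers and no fixed vertex.
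\end{letterthm}

Since the JSJ decomposition governs automorphisms, Theorem \ref{thm: A} has the following consequence.

\begin{letterthm}\label{thm: C}
Let $G$ and $H$ be torsion-free, hyperbolic, virtually special groups with $\wh G\cong\wh H$. Then $\mathrm{Out}(G)$ is finite if and only if $\mathrm{Out}(H)$ is finite.
\end{letterthm}

\medskip

We now describe the proofs. The starting point is the method of Wilton and Zalesskii \cite{WZ17}: malnormality of quasiconvex subgroups survives in $\wh G$, so splittings of $G$ give acylindrical actions on profinite trees, and one can study $\wh G$ by induction on a malnormal hierarchy. Acylindricity reduces Theorem \ref{thm: A} to showing that the vertex groups of $G$ are elliptic in the profinite JSJ tree of $H$. For 3-manifolds one would now use Poincar\'e duality, or the rarity of $\wh\Z^2$ subgroups. Neither is available here, since the edge groups of $H$ appear to $G$ as unknown procyclic subgroups. Our substitute is a vanishing theorem.

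\begin{letterthm}\label{thm: D}
Let $G$ be one-ended, hyperbolic and virtually special, and let $p$ be a prime.
\begin{enumerate}
\item $H^1(G;\F_p[[\wh G]])=0$.
\item If $\partial G$ has no local cut points, then $H^1(G;\F_p[[\wh G/C]])=0$ for every closed procyclic subgroup $C$ of $\wh G$.
\end{enumerate}
\end{letterthm}

Item 1 says that the full preimage of any loop bounds mod $p$ in some finite cover. It bounds an infinite chain in the universal cover, and the problem is to make that chain periodic. We do this in Sections \ref{sec: flows} and \ref{sec: one-ended}, by induction on the malnormal hierarchy.

For item 2, we cut a finite cover along a hyperplane that $C$ crosses. The resulting pieces act freely on the coset space, so item 1 applies to their one-ended factors. In Section \ref{sec: rigid} we show that these factors are large enough to force vanishing. One-ended subgroups were constructed by similar deletions in \cite{Wil12,Wil24}. Section \ref{sec: relative} treats rigid vertex groups by Dehn filling, and Section \ref{sec: JSJ} assembles the proof of Theorem \ref{thm: A}.

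\section{Hierarchies, fillings and JSJ trees}

A group is \emph{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex. A statement holds for \emph{all deep $N\le G$} if it holds for every finite-index normal subgroup $N$ contained in some fixed subgroup of finite index. An object is \emph{periodic} if it is invariant under a subgroup of finite index. We use the following results without further comment.

\begin{theorem}[\cite{HW,Wise,Min}; see also {\cite[\S1]{WZ17}}]
Let $G$ be hyperbolic and virtually special.
\begin{enumerate}
\item Some subgroup of finite index can be built from trivial groups by finitely many amalgamations and HNN extensions over malnormal quasiconvex subgroups.
\item Quasiconvex subgroups of $G$ are virtually special, and their double cosets are separable. In particular, the closure in $\wh G$ of a quasiconvex subgroup is its profinite completion.
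\item If $G$ is non-elementary, then it virtually maps onto a non-abelian free group.
\end{enumerate}
\end{theorem}

\begin{theorem}[Wilton--Zalesskii {\cite[\S3]{WZ17}}]\label{thm: WZ}
Let $G$ be torsion-free, hyperbolic and virtually special. The closures of a finite malnormal family of quasiconvex subgroups form a malnormal family in $\wh G$.
\end{theorem}

We shall also need malnormality to hold in certain quotients.

\begin{theorem}[Wise, Osin]\label{thm: filling}
Let $G$ be as in Theorem \ref{thm: WZ}, with a finite malnormal family of quasiconvex subgroups $\{H_j\}$. Fix finitely many distinct conjugates of the $H_j$. For all deep $N\le G$, the quotient $G/\langle\langle N\cap H_j\rangle\rangle$ is hyperbolic and virtually special, its finite subgroups are conjugate into the images of the $H_j$, and the images of the given conjugates intersect pairwise trivially.
\end{theorem}
\begin{proof}
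The first assertion is the Malnormal Special Quotient Theorem \cite{Wise}, and the second holds for all long fillings of a torsion-free group (see \cite{DG}). For the third, fix $g$, and suppose that $h=gh'g^{-1}$ in the quotient, with $h\in H_j$ and $h'\in H_k$. This relation has bounded relative length. Osin's bound on isolated components \cite[\S4]{Osin} lets us choose $h$ and $h'$ from a finite set independent of $N$. For deep $N$ the relation then holds in $G$, where malnormality applies.
\end{proof}

Next we recall the JSJ tree. We subdivide those edges of Bowditch's tree that join two non-elementary vertices. For a virtual surface group, the tree is a single Fuchsian vertex.

\begin{theorem}[Bowditch \cite{Bow98}, Swarup \cite{Swarup}]\label{thm: Bowditch}
A one-ended hyperbolic group $G$ acts minimally, with quasiconvex stabilizers, on a tree $T$ that depends only on $\partial G$. It has the following properties.
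\begin{enumerate}
\item Each vertex is \emph{elementary}, (hanging) \emph{Fuchsian} or \emph{rigid}, and each edge has exactly one elementary endpoint. Elementary vertices have finite valence, and their stabilizers are distinct maximal two-ended subgroups. No vertex of valence two has two Fuchsian neighbours.
\item A rigid vertex group does not split over a finite or two-ended subgroup relative to its edge groups. If $G$ is torsion-free, a Fuchsian vertex group is the fundamental group of a compact hyperbolic surface, and its edge groups are the boundary subgroups.
\item $\partial G$ has no cut point. For each local cut point $\xi$ there is a point $\eta$ such that the ends of $\partial G\sm\{\xi\}$ correspond bijectively to the components of $\partial G\sm\{\xi,\eta\}$.
\item Every cut pair lies in the limit set of an elementary or Fuchsian vertex group, and none separates the limit set of a rigid vertex group. Linked pairs in the limit set of a Fuchsian vertex group separate each other in $\partial G$.
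\end{enumerate}
\end{theorem}

Finally, we record two facts about ends. A \emph{free splitting} is a minimal action on a tree, possibly a point, with trivial edge stabilizers. Each oriented edge $\epsilon$ of a free splitting of a hyperbolic group $A$ points towards a clopen subset $Y_\epsilon\subseteq\partial A$. Two subsets are \emph{nested} if one of their four corners is empty.

\begin{theorem}\label{thm: ends}
Let $A$ be torsion-free, hyperbolic and non-cyclic.
\begin{enumerate}
\item \emph{(Stallings, Dunwoody; see \cite{DD,Bow02}.)} A non-trivial Boolean algebra of clopen subsets of $\partial A$, invariant under $W\le A$, contains a proper non-empty set nested with its $W$-translates. A proper non-empty clopen set nested with its $A$-translates is of the form $Y_\epsilon$, for a free splitting with one orbit of edges.
\item \emph{(\cite[Theorem 18]{Wil12}.)} Suppose that $A$ acts minimally on a tree with infinite cyclic edge stabilizers. If each non-cyclic vertex group is freely indecomposable relative to its edge groups, then $A$ is one-ended.
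\end{enumerate}
\end{theorem}

\section{Profinite trees and cocycles}

We refer to \cite{Ribes} for profinite graphs. Ours have closed edge sets. A profinite graph with edges $E$ and vertices $V$ is a \emph{profinite tree} if
\begin{equation}\label{eqn: tree}
0\to\F_p[[E]]\to\F_p[[V]]\to\F_p\to0
\end{equation}
is exact for every prime $p$. A finite group acting on a profinite tree fixes a vertex, and non-empty fixed sets are subtrees. Suppose that a residually finite group $G$ acts cocompactly on a tree $T$, and that all finite-index subgroups of the stabilizers are separable. Then $\wh G$ acts on a profinite tree $\wh T$ with the same quotient graph, whose stabilizers are conjugate to the completions of those of $T$. This defines the \emph{profinite JSJ tree}.

From now on $\F=\F_p$. If $G$ is finitely generated and $M$ is a profinite $\wh G$-module, then every cocycle $d:G\to M$ extends continuously to $\wh G$. Thus $H^1(G;M)$ depends only on $\wh G$. A cocycle defines an affine action $m\mapsto gm+d(g)$ on $M$. We call a subgroup, or an element, \emph{null} if it has a fixed point. Equivalently, the class of $d$ restricts to zero on it.

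\begin{lemma}\label{lem: modules}
Let $G$ be non-elementary, hyperbolic and virtually special, and let $\wh G$ act on a profinite space $X$.
\begin{enumerate}
\item If $A\le G$ is infinite and quasiconvex, and $\wh A$ acts freely on $X$, then $\F[[X]]$ is a product of copies of $\F[[\wh A]]$, and $A$ fixes no non-zero vector.
\item Let $C\le\wh G$ be procyclic, with Sylow $p$-subgroup $C_p$. If
\[
H^1(N;\F[[\wh N/(C_p\cap\wh N)]])=0
\]
for some finite-index normal subgroup $N$, then $H^1(G;\F[[\wh G/C]])=0$.
\item If $H^1(G;\F[[O]])=0$ for every orbit $O\subseteq X$, then $H^1(G;\F[[X]])=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a closed subgroup $L$ of a profinite group $K$ has index divisible by $p^\infty$, then $\F[[K/L]]$ has no non-zero invariant vector. Item 1 follows, since free actions admit continuous sections.

In item 2, $\F[[\wh G/C]]$ is a direct summand of $M=\F[[\wh G/C_p]]$. The Sylow subgroups of $\wh G$ are not virtually procyclic, so $M^N=0$ and $H^1(G;M)$ embeds in $H^1(N;M)^G$. Now $M$ splits according to the $\wh N$-orbits, and $G$ permutes the summands transitively. Hence $H^1(N;M)=0$.

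For item 3, note that $H^1(G;\F[[X]])$ is dual to $H_1(G;C(X,\F))$, where the coefficients are the locally constant functions. A cycle that bounds over an orbit bounds over an invariant clopen neighbourhood of it, and $X$ can be partitioned into finitely many such sets.
\end{proof}

An action of a profinite group $K$ on a profinite tree gives a cocycle $K\to\F_p[[E]]$, by (\ref{eqn: tree}). Subgroups that fix a vertex are null. On each open subgroup $U$, the cocycle induces a homomorphism $U\to\F_p[[U\backslash E]]$, whose image is $H_1$ of the quotient graph.

\begin{lemma}\label{lem: fixed}
If these homomorphisms vanish for every $p$ and every open normal $U$, then $K$ fixes a vertex.
\end{lemma}
\begin{proof}
Each quotient graph is a profinite tree, on which the finite group $K/U$ fixes a vertex. Pass to the inverse limit.
\end{proof}

Let $C\cong\Z_p$ be a subgroup of $\wh G$, and let $N\le G$ have finite index. Counting crossings with an edge of $N\backslash T$ defines a homomorphism $\phi:\wh N\to\Z_p$. We say that the edge \emph{detects} $C$ if $\phi$ is non-zero, and hence injective, on $C\cap\wh N$. In that case $\ker\phi$ acts freely on $\wh N/(C\cap\wh N)$. Moreover, in any further finite cover, some edge above the given one detects $C$. We use the same language for hyperplanes in special cube complexes.

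\begin{lemma}\label{lem: detect}
If $C\cong\Z_p$ acts freely on $\wh T$, then an edge of some $N\backslash T$ detects $C$.
\end{lemma}
\begin{proof}
As $\F[[V]]$ is free over $C$, the map $H_1(C;\F)\to\F[[C\backslash E]]$ is injective. It remains so after projecting to $\F[\wh N\backslash E]$, for some open $\wh N\ge C$.
\end{proof}

\section{Periodic flows}\label{sec: flows}

In this section we find periodic solutions to certain infinite linear systems. Throughout, $A$ is torsion-free, hyperbolic and virtually special. The first lemma is a familiar counting argument, in the spirit of the gluing equations of \cite{Agol}.

\begin{lemma}\label{lem: gluing}
Let a group $N$ act cocompactly on a tree, without inversions. Suppose that each vertex or edge $c$ carries a non-empty finite affine space $\Sigma_c$, on which its stabilizer acts trivially. Suppose that there are affine surjections from vertex spaces to incident edge spaces, and that all these data are equivariant. Then every element of every $\Sigma_c$ extends to a periodic compatible choice of elements, one from each space.
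\end{lemma}
\begin{proof}
The data descend to the quotient graph. Take $n$ copies of each cell $c$ of that graph, where all the $|\Sigma_c|$ divide $n$, and decorate them evenly with the elements of $\Sigma_c$. The fibres of an affine surjection have equal size, so the copies can be assembled into a finite cover with compatible decorations. Lift the tree to this cover, through a suitable copy of the given cell.
\end{proof}

\begin{lemma}\label{lem: chains}
Let $A$ act freely and cocompactly on a possibly disconnected graph $\Delta$. Let $\phi$ be a possibly infinite 1-chain over $\F$ whose boundary $d$ is periodic, and let $F$ be a finite set of edges. Then some periodic chain has boundary $d$ and agrees with $\phi$ on $F$.
\end{lemma}
\begin{proof}
For deep $N\le A$, the sum of $d$ over each component of $N\backslash\Delta$ is zero. Indeed, finite components of $\Delta$ embed in the quotient. Infinite components have infinite stabilizers, so their sums become multiples of $p$.

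If there is no $N$-invariant solution, then some component $Z$ of $(N\backslash\Delta)\sm F$ has $d(1_Z)\ne\phi(\delta1_Z)$. Suppose that this happens for cofinally many $N$. We may assume that $u=\delta1_Z$, a cochain supported on $F$, is independent of $N$.

Regard $u$ as a cochain on $\Delta$. A loop, or a line invariant under an infinite cyclic subgroup, projects to a loop in $N\backslash\Delta$. By separability, the projection creates no new crossings with $F$ when $N$ is deep. So $u$ vanishes on all such loops and lines. Any two infinite components of $\Delta\sm F$ in the same component of $\Delta$ contain the two ends of such a line. Hence $u=\delta f$ with $f$ finitely supported. The image of $f$ in $N\backslash\Delta$ differs from $1_Z$ by a locally constant function, so $d(1_Z)=d(f)=\phi(u)$. This is a contradiction.
\end{proof}

Fix a free splitting $\Theta$ of $A$. A \emph{cut} is a locally constant function $\partial A\to\F$ that is constant on the limit set $\partial A_x$ of each vertex stabilizer. Equivalently, it is a linear combination of constants and characteristic functions of the sets $Y_\epsilon$. We identify sets with their characteristic functions.

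A \emph{flow} on $A$ is a linear functional on cuts that kills the constants. Equivalently, it is an antisymmetric function on the oriented edges of $\Theta$, with total outflow zero at each vertex that has trivial stabilizer. A non-trivial quasiconvex subgroup $W$ has its own cuts and flows, defined by its minimal subtree. Restricting cuts to $\partial W$ turns a flow on $W$ into a flow on $A$.

\begin{definition}
A \emph{pattern} is an $A$-set $I$ with finitely many orbits, whose stabilizers $W_i$ are non-trivial and quasiconvex, and satisfy $W_i\cap W_j=1$ for $i\neq j$. It is \emph{taut} if every non-constant cut is non-constant on at least two of the sets $\partial W_i$. Given a finite-index normal subgroup $N\le A$, a \emph{label} at $i$ is a flow on $W_i$ that is invariant under $N\cap W_i$.
\end{definition}

Here is the main result of this section. The point is that all the labels in the solution have the same period as the prescribed one.

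\begin{proposition}\label{prop: labels}
Let $I$ be a taut pattern and $a$ a periodic flow on $A$. For all deep $N\le A$, any label at any one index extends to a periodic family of labels $(b_i)_{i\in I}$ with $\sum_ib_i=a$.
\end{proposition}

We may assume that $\Theta$ is not a point. Let $\Theta_i$ be the minimal subtree of $W_i$. For an edge $\epsilon$, let $I_\epsilon$ be the finite set of $i$ with $\epsilon\subseteq\Theta_i$. For a vertex $x$, let $I_x$ be the union of the $I_\epsilon$ over the edges at $x$. When $x$ is understood we write $H_i=W_i\cap A_x$, and call $i$ \emph{anchored} if $H_i\ne1$. For $I'\subseteq I$, let $\cB(I')$ be the algebra of cuts that are constant on $\partial W_j$ for all $j\notin I'$.

\begin{lemma}\label{lem: finite}
If $I'$ is finite then so is $\cB(I')$.
\end{lemma}
\begin{proof}
Two subtrees $\Theta_i$ and $\Theta_j$ share only finitely many edges, since the actions on them are cocompact and $W_i\cap W_j=1$. Choose a finite subtree $F$ that meets each $\Theta_i$, for $i\in I'$, and contains every edge lying in two of them. For $m\in\cB(I')$ and $j\notin I'$, write $m(j)$ for the value of $m$ on $\partial W_j$.

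Let $\epsilon$ be an edge leaving $F$. If $m(j)=0$ for all $j\in I_\epsilon\sm I'$, then $mY_\epsilon$ is non-constant on at most one $\partial W_i$, so it is zero by tautness. Thus $mY_\epsilon$ is determined by these values. It therefore suffices to prove the following, for each vertex $x\in F$ with $A_x\neq1$. There is a finite subset of $I_x$ outside which $m(j)=0$, for every $m\in\cB(I')$ that vanishes on $\partial A_x$. Note that, for each such $m$, we have $m(j)=0$ for all anchored $j\in I_x\sm I'$ and for all but finitely many of the others.

Let $I''$ be either empty or a single anchored element of $I'$. Define a graph $\Gamma(I'')$ on $I_x\sm I''$ as follows. For each edge $\epsilon$ leaving $x$, consider the cuts supported in $Y_\epsilon$ that are constant on $\partial W_k\cap Y_\epsilon$ for all $k\notin I''$. Join two elements of $I_\epsilon\sm I''$ if no such cut distinguishes them. Each component of $\Gamma(I'')$ is infinite or contains an anchored vertex. Otherwise, adding up suitable cuts from finitely many $Y_\epsilon$ would give a non-constant element of $\cB(I'')$. Also, $m(j)$ is constant along the edges that come from $\epsilon$, provided that $\epsilon\not\subseteq F$ and $I_\epsilon\cap I'\subseteq I''$.

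Map the edges at $x$ and the unanchored elements of $I_x$ equivariantly to $A_x$, with its word metric. The edges $\epsilon$ with $\epsilon\subseteq F$ or $I_\epsilon\cap I'\neq\varnothing$ lie at bounded distance from the quasiconvex set $Q=\{1\}\cup\bigcup_{i\in I'}H_i$.

By cocompactness, each unanchored $j$ is joined by a bounded path in $\Gamma(\varnothing)$ either to an anchored vertex, or to a translate of one of finitely many lines of unanchored vertices, each invariant under an infinite cyclic group. These lines are uniform quasigeodesics. If $j$ is far from $Q$, then one half of the line stays far from $Q$. Hence there is an $R$ such that $m(j)=0$ whenever $d(j,Q)>R$.

It remains to treat those $j$ that lie within $R$ of some $H_i$, with $i\in I'$, and far from $1$. Use $\Gamma(\{i\})$ and the cocompactness of $H_i$ on its $R$-neighbourhood. A bounded path joins $j$ to an anchored vertex, or to a vertex at distance more than $R$ from $H_i$, or to an $H_i$-translate of one of finitely many quasigeodesic lines in that neighbourhood. In the last case, one half of the line stays far from $1$. The coarse intersection of $H_i$ with the other subgroups in $Q$ is bounded, so $m$ is constant along these paths. In all three cases $m(j)=0$.
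\end{proof}

Call a family of labels on $I'\subseteq I$ \emph{admissible} if $\sum_{i\in I'}b_i(m)=a(m)$ for all $m\in\cB(I')$. We now translate admissibility on $I_x$ into a problem on a graph.

For each edge $\epsilon$ leaving $x$, the elements of $\cB(I_\epsilon)$ supported in $Y_\epsilon$ form a finite algebra, by Lemma \ref{lem: finite}. Its atoms partition $Y_\epsilon$, and we call them \emph{nodes}. Together with the constants, the nodes at $x$ span $\cB(I_x)$. Let $L$ be the bipartite graph in which $i\in I_x$ is joined to each node $\nu$ that meets $\partial W_i$. The action of $A_x$ on $L$ is cocompact, and it is free away from the anchored vertices.

Labels on $I_x$ define a \emph{flux} $\phi(i,\nu)=b_i(\nu)$ on each edge of $L$. They are admissible exactly when
\begin{equation}\label{eqn: node}
\textstyle\sum_i\phi(i,\nu)=a(\nu)\quad\text{for every node }\nu.
\end{equation}
The fluxes automatically satisfy
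\begin{equation}\label{eqn: index}
\textstyle\sum_\nu\phi(i,\nu)=0\quad\text{for every unanchored }i.
\end{equation}

\begin{lemma}\label{lem: realize}
For all deep $N$, an assignment of fluxes at $i$ comes from a label, provided that it is $(N\cap H_i)$-invariant if $i$ is anchored, and satisfies (\ref{eqn: index}) if not.
\end{lemma}
\begin{proof}
Suppose that $W_i$ does not act freely on $\Theta_i$. Then each node $\nu$ adjacent to $i$ contains the limit set of a non-trivial vertex stabilizer of $W_i$, say at $y_\nu$. The segments $[x,y_\nu]$ in the anchored case, and $[y_{\nu'},y_\nu]$ in the unanchored case, are flows. Their fluxes are $1_\nu$ and $1_\nu-1_{\nu'}$ respectively. If $W_i$ acts freely, use instead an axis from $\nu'$ to $\nu$. Up to the action of $H_i$, only finitely many such paths $\ell$ are needed.

The restrictions of the nodes to $\partial W_i$ can be written using finitely many $H_i$-orbits of edges. The elements $g\in W_i$ for which $g\ell$ contains one of these edges form finitely many double cosets $H_ig\,\mathrm{Stab}(\ell)$, and a deep $N$ meets only the trivial one. So the sum of the $(N\cap W_i)$-translates of $\ell$ is a label with the same fluxes as the sum of the $(N\cap H_i)$-translates. These fluxes span all the permitted assignments.
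\end{proof}

\begin{lemma}\label{lem: extend}
For all deep $N$ the following holds. If $\epsilon$ is an edge at $x$ and $I'\subseteq I_\epsilon$, then admissible labels on $I'$ extend to admissible labels on $I_x$ that are periodic under $A_x$.
\end{lemma}
\begin{proof}
There are finitely many orbits of triples $(x,\epsilon,I')$, so we may fix one. Take $N$ to preserve $a$. Let $\Delta$ be the locally finite graph obtained by deleting the anchored vertices of $L$. Call an edge of $L$ \emph{external} if it has an anchored endpoint.

The given fluxes on $I'$ extend to some solution $\phi$ of (\ref{eqn: node}) and (\ref{eqn: index}). Indeed, the only obstructions come from the finite components of $\Delta\sm I'$ whose neighbours all lie in $I'$. Such a component must be \emph{balanced}, meaning that the flux entering it equals the sum of $a(\nu)$ over its nodes. The union of these nodes lies in $\cB(I')$, so this follows from admissibility. If $A_x=1$, then Lemma \ref{lem: realize} finishes the proof. Assume that $A_x\ne1$. By tautness, each finite component of $\Delta$ is then adjacent to at least two anchored vertices.

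We next choose periodic fluxes on the external edges. Let $E_0$ be the finite set of external edges attached to those finite components of $\Delta\sm I'$ that are adjacent to $I'\cap\Delta$. Let $P$ be the finite set of anchored vertices that lie in $I'$ or are incident to $E_0$. Let $\cJ$ be the set of finite components of $\Delta$ adjacent to two vertices of $P$. It is finite, because the groups $H_q$, for $q\in P$, intersect pairwise trivially. Let $E$ consist of $E_0$, the external edges attached to members of $\cJ$, and the external edges at $I'$. None of these sets depends on $N$.

By Theorem \ref{thm: filling} and residual finiteness of the filling, for deep $N$ there is a finite-index normal subgroup $A_1\le N\cap A_x$ of $A_x$ with two properties. First, $A_1\cap H_i=N\cap H_i$ for all $i\in I_x$. Second, the groups $H_q$, for $q\in P$, intersect pairwise trivially in $A_x/A_1$. We claim that, for deep $N$:
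\begin{enumerate}
\item[(a)] two distinct edges of $E$ in the same $A_1$-orbit have a common endpoint $i\in I'$, and differ by an element of $N\cap H_i$;
\item[(b)] a finite component $J$ of $\Delta$ adjacent to two vertices of $A_1P$ lies in $A_1\cJ$.
\end{enumerate}
Assertion (a) follows from separability of the $H_i$. For (b), let $J$ be adjacent to distinct vertices $i_1\in A_1q_1$ and $i_2\in A_1q_2$, with $q_1,q_2\in P$. There are finitely many $A_x$-orbits of pairs adjacent to a common finite component. By separability of double cosets, $(q_1,q_2)=g(i_1,i_2)$ for some $g\in A_x$. Then $g\in H_{q_1}A_1\cap H_{q_2}A_1=A_1$, and $gJ\in\cJ$.

By (a), the restriction of $\phi$ to $E$ extends to an $A_1$-invariant function $\psi$ on the external edges. It balances the members of $A_1\cJ$. By (b), every other finite component of $\Delta$ has an external edge outside $A_1E$. Adjusting $\psi$ equivariantly on these edges balances all the finite components.

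Every finite component of $\Delta\sm I'$ is now balanced, since $\psi=\phi$ on $E_0$. So $\psi$ and the given fluxes extend to a solution of (\ref{eqn: node}) and (\ref{eqn: index}). By Lemma \ref{lem: chains}, the solution can be chosen periodic. Choose a finite-index subgroup of $A_1$ that preserves it, and under which the elements of $I'$ lie in distinct orbits. Keep the given labels on $I'$, apply Lemma \ref{lem: realize} to one index in each remaining orbit, and extend equivariantly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: labels}]
Let $\Sigma_\epsilon$ be the finite affine space of admissible labellings of $I_\epsilon$. For deep $N'\le N$, let $\Sigma_x$ be the space of $(N'\cap A_x)$-invariant admissible labellings of $I_x$. By Lemma \ref{lem: extend}, these spaces are non-empty and the maps $\Sigma_x\to\Sigma_\epsilon$ are onto. By tautness, any single label is admissible, so it occurs in these spaces. Apply Lemma \ref{lem: gluing}. Each $\Theta_i$ is connected, so we obtain a well-defined periodic family of labels, with $b_i=0$ when $\Theta_i$ is a point. Since $Y_\epsilon\in\cB(I_\epsilon)$, its sum is $a$.
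\end{proof}

\section{One-ended groups}\label{sec: one-ended}

In this section we prove item 1 of Theorem \ref{thm: D}. Let $V$ be one-ended, torsion-free, hyperbolic and virtually special. Call a minimal $V$-tree \emph{malnormal} if it is not a point, $V$ preserves its bipartition, its edge stabilizers are quasiconvex, and no non-trivial element fixes two edges. The edges at a vertex $v$ then form a pattern for $V_v$. We first make these patterns taut, by an unfolding argument of the kind used in \cite{DF,SS}.

\begin{lemma}\label{lem: unfold}
Given a malnormal tree, there is another whose vertex groups are free factors of the original ones, with the following property. Every non-constant locally constant function on any $\partial V_v$ is non-constant on $\partial V_e$ for at least two edges $e$ at $v$.
\end{lemma}
\begin{proof}
Among malnormal trees with such vertex groups, minimize the sum of $2\,\mathrm{rank}(V_e)-1$ over the orbits of edges. Put $A=V_v$. A locally constant function that is constant on every $\partial V_e$ is constant. Otherwise, by Theorem \ref{thm: ends}, $A$ would split freely relative to its edge groups, and so $V$ would split freely.

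Let $\cB_e$ be the Boolean algebra of clopen subsets of $\partial A$ that separate no $\partial V_{e'}$ with $e'\ne e$. Suppose that $Y\in\cB_e$ and $Y'\in\cB_{e'}$, with $e\neq e'$. After taking complements, $Y$ misses $\partial V_{e'}$ and $Y'$ misses $\partial V_e$. Then $Y\cap Y'$ separates none of these limit sets, so it is empty. Thus $Y$ and $Y'$ are nested. If $\cB_e$ is non-trivial, Theorem \ref{thm: ends} now gives a non-trivial free splitting $\Theta$ of $A$, each edge of which lies in the minimal subtree of exactly one edge group.

Replace $v$ by the vertices of $\Theta$. Replace each edge $e'=(v,w)$ by edges joining $w$ to all vertices of the minimal subtree of $V_{e'}$. Doing this equivariantly yields a tree, and its minimal subtree is malnormal. The group $V_e$ has been replaced by the factors of a non-trivial free splitting. By Grushko's theorem the sum has decreased, which is a contradiction.
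\end{proof}

Fix $\zeta\in H^1(V;\F[[\wh V]])$. By Lemma \ref{lem: modules}, a non-trivial element of $V$ has at most one fixed point for the affine action. By Shapiro's lemma, $\zeta$ gives a homomorphism $\zeta_N:N\to\F$ for each finite-index normal subgroup $N$. These satisfy $\zeta_{N_1}=\zeta_N\circ\mathrm{tr}$ when $N\le N_1$, where $\mathrm{tr}$ is the transfer on first homology. By compactness, a subgroup $A$ is null if and only if every $\zeta_N$ kills every $N\cap A^g$.

To evaluate these homomorphisms we use flows. Let $\Theta$ be a free splitting of a quasiconvex subgroup $A$, and let $U\le A$ have finite index. An element $\gamma\in U$, with fixed points $\gamma^\pm\in\partial A$, defines the flow
\[
m\mapsto\sum_{u\in U/\langle\gamma\rangle}\bigl(m(u\gamma^+)-m(u\gamma^-)\bigr).
\]
This identifies $H_1(U;\F)$, modulo elliptic elements, with the space of $U$-invariant flows that descend to cycles in $U\backslash\Theta$. Transfer does not change the flow. Every periodic flow descends to a cycle for deep $U$, since the outflows at vertices with infinite stabilizer become multiples of $p$.

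\begin{lemma}\label{lem: full}
Let $A\le V$ be quasiconvex, and suppose that its one-ended free factors are null. Then $A$ has a free splitting with null vertex stabilizers in which every null element is elliptic.
\end{lemma}
\begin{proof}
The Grushko splitting has null vertex stabilizers, and chains of free factor systems have bounded length. So we may choose a free splitting $\Theta$ with null vertex stabilizers and a maximal set of elliptic elements. Suppose that some null $g$ is not elliptic. Roots of null elements are null, so we may assume that $\langle g\rangle$ is maximal cyclic.

Take the Grushko splitting relative to $g$ and the vertex groups of $\Theta$, and let $B$ be the factor containing $g$. It suffices to show that $B$ is null, since this contradicts maximality. We may assume that $B$ is not cyclic.

The pattern $B/\langle g\rangle$ is taut for the minimal $B$-subtree of $\Theta$. Indeed, a cut that is constant on all translates of $\partial\langle g\rangle$ is constant, by Theorem \ref{thm: ends}. If $m$ is constant on all of them except $\partial\langle g\rangle$, it follows that $gm-m=0$. The north--south dynamics of $g$ then force $m$ to be constant.

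Apply Proposition \ref{prop: labels} to the flow of any element $\gamma$ of a finite-index subgroup of $B$. It shows that some transfer of $\gamma$ is homologous to a sum of elliptic elements and conjugates of powers of $g$. Hence a class in $H^1(B;\F[[\wh B]])$ vanishes if all of these elements are null for it. By Lemma \ref{lem: modules}(1), $B$ is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: D}(1)]
By Shapiro's lemma, the assertion is unchanged on passing to a subgroup of finite index. We prove it for all one-ended quasiconvex subgroups $V$ of a group with a malnormal quasiconvex hierarchy, by induction on the length of the hierarchy.

If $V$ is elliptic in the first splitting, we are done. Otherwise, after passing to a subgroup of index at most two, $V$ has a malnormal tree $T$. By induction, the one-ended free factors of its vertex groups are null for any given $\zeta$. Apply Lemma \ref{lem: unfold}, and then give each $V_v$ the free splitting from Lemma \ref{lem: full}. The pattern at each vertex is taut. In the splitting at either endpoint of an edge $e$, the non-trivial vertex stabilizers of $V_e$ are its maximal non-trivial null subgroups. So the two endpoints define the same cuts and flows on $V_e$.

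Let $N_1$ be normal of finite index, and let $\gamma\in N_1$ fix a vertex $v_0$. Let $a_{v_0}$ be the flow of $\gamma\in N_1\cap V_{v_0}$. Define $a_v$ equivariantly on $N_1v_0$, and to be zero elsewhere. Fix a deep $N_2\le N_1$, and let $\Sigma_e$ be the space of $(N_2\cap V_e)$-invariant flows on $V_e$. For deep $N_3\le N_2$, let $\Sigma_v$ be the space of $(N_3\cap V_v)$-invariant families $b_e\in\Sigma_e$, indexed by the edges at $v$, with sum $a_v$. By Proposition \ref{prop: labels}, the maps $\Sigma_v\to\Sigma_e$ are onto. Lemma \ref{lem: gluing} gives a periodic family $(b_e)$ on the whole of $T$.

For deep $N$, all these flows define classes in $H_1(N;\F)$, modulo null elements. Summing over each side of the bipartite graph $N\backslash T$ gives
\[
\mathrm{tr}(\gamma)=\sum_v[a_v]=\sum_e[b_e]=\sum_w[a_w]=0,
\]
where $v$ ranges over the side containing $v_0$ and $w$ over the other side. Thus $\zeta_{N_1}(\gamma)=0$, and every vertex group is null. Edge groups are non-trivial, so adjacent vertex groups have the same fixed point. Therefore $\zeta=0$.
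\end{proof}

\section{Rigid groups}\label{sec: rigid}

Now suppose that $\partial G$ is connected and has no local cut points. Let $G_0$ be a finite-index normal subgroup which is the fundamental group of a compact special cube complex, and let $X$ be the universal cover of that complex.

Mackay showed that $\partial G=\partial X$, with a visual metric, is \emph{annularly linearly connected} \cite[proof of Corollary 1.2]{Mackay}. That is, for some $L\ge1$, any two points at distance $s$ from a point $z$ are joined by a path whose distance from $z$ stays in $[s/L,2Ls]$. By cocompactness, one $L$ serves for the metrics based at all vertices.

Given a family $\cH$ of hyperplanes and a vertex $x$, call $\xi\in\partial X$ \emph{$r$-clear} if the geodesic ray from $x$ to $\xi$ stays at distance more than $r$ from every member of $\cH$. The next proof is a detour argument, as in \cite{MS}.

\begin{lemma}\label{lem: detour}
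For each $r\ge0$ there is an $r'\ge r$ with the following property. Suppose that the members of $\cH$ are at distance more than $r'$ from each other and from $x$. Then there are at least two $r$-clear points, and any two $r'$-clear points lie in a connected set of $r$-clear points.
\end{lemma}
\begin{proof}
Use the visual metric at $x$, with parameter $\varepsilon$, and put $\rho=1/(16L^2)$. For $h\in\cH$, let $z_h$ be the endpoint of a ray passing uniformly close to the point of $h$ nearest to $x$. Since $h$ is convex, rays that come within $r$ of $h$ end within $s_h=Ke^{-\varepsilon d(x,h)}$ of $z_h$, where $K=K(r)$. Let $Z_n$ consist of those $z_h$ with $\rho^{n+1}<s_h\le\rho^n$. Conversely, a ray that ends within $20L^2\rho^n$ of $z_h\in Z_n$ passes a bounded distance from the nearest point of $h$. So, if $r'$ is large, only large $n$ occur, and the points of $Z_n$ are more than $20L^2\rho^n$ from each other and from all $r'$-clear points.

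Join two $r'$-clear points by a path, and modify it for each $n$ in turn. For each $z\in Z_n$, consider the portion between the first and last visits to the closed ball $B(z,4L\rho^n)$. Replace it by a path whose distance from $z$ lies in $[4\rho^n,8L^2\rho^n]$. The new path stays at least $4\rho^n$ from $Z_n$, and lies in the $16L^2\rho^n$-neighbourhood of the old one. Since $\sum_{k>n}16L^2\rho^k\le2\rho^n$, any Hausdorff limit of these paths stays at least $2\rho^n$ from each $Z_n$. It is the required connected set.

For the first assertion, start with a path whose endpoints are a definite distance apart. If an endpoint lies in one of the balls, truncate the path instead, which moves that endpoint by at most $8L\rho^n$. The endpoints remain distinct in the limit.
\end{proof}

\begin{lemma}\label{lem: two hyperplanes}
Let $C\cong\Z_p$ be a subgroup of $\wh G_0$, and let $R>0$. There is a finite-index $N\le G_0$, normal in $G$, such that $C$ is detected by two distinct hyperplanes of $N\backslash X$, all of whose lifts to $X$ are pairwise more than $R$ apart.
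\end{lemma}
\begin{proof}
The complex $G_0\backslash X$ maps to a Salvetti complex, making $G_0$ a virtual retract of a right-angled Artin group $\Gamma$ \cite{HW}. In particular, $\wh G_0\le\wh\Gamma$. Each standard generator $t$ is the stable letter of an HNN splitting of $\Gamma$, whose vertex group is the image of the retraction that kills $t$. An element that is elliptic in the corresponding profinite tree is conjugate to its image under this retraction. The composite of all the retractions is trivial, so only the identity is elliptic in all the trees. Non-trivial closed subgroups of $C$ are open, so $C$ acts freely on one of the trees.

By Lemma \ref{lem: detect}, a hyperplane in a finite cover of the Salvetti complex detects $C$. Hence so does a component of its preimage in the induced cover of $G_0\backslash X$. Passing to a deep $N'$, we obtain a hyperplane $Y$ of $N'\backslash X$ that detects $C$. By separability of its stabilizer, we may assume that its lifts are more than $R$ apart.

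Let $\phi$ be the crossing homomorphism of $Y$, and let $c$ generate $C\cap\wh N'$. Choose $k$ with $\phi(c)\not\equiv0\bmod p^k$, and pass to the cyclic cover of degree $p^k$ defined by $\phi$. There $c$ permutes the lifts of $Y$ without a fixed point. It preserves the non-empty set of lifts that detect $C$, because it centralizes $C$. So at least two lifts detect $C$. Finally, pass to a subgroup that is normal in $G$, and choose a detecting hyperplane above each of the two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: D}(2)]
By Lemma \ref{lem: modules}(2) and item 1, we may assume that $C\cong\Z_p$ and $C\le\wh G_0$. In the notation of Lemma \ref{lem: detour}, put $r_0=0'$ and $r_1=(r_0+1)'$. Apply Lemma \ref{lem: two hyperplanes} with $R=2r_1+2$. Let $\cH_1$ and $\cH_2$ be the families of lifts of the two hyperplanes. It suffices to show that each cocycle from $N$ to $M=\F[[\wh N/(C\cap\wh N)]]$ has a fixed point.

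Let $\cH$ be $\cH_1$, $\cH_2$ or their union, and let $x$ be a vertex at distance more than $r_1$ from $\cH$. Let $U$ be the stabilizer in $N$ of the complementary region of $\cH$ that contains $x$. It is quasiconvex, and $\wh U$ acts freely on $\wh N/(C\cap\wh N)$. By Lemma \ref{lem: detour}, the $r_0$-clear points lie in one component of $\partial U$, and this component is not a point. Its stabilizer is therefore a one-ended free factor $V(x,\cH)$ of $U$. By item 1 and Lemma \ref{lem: modules}(1), this factor has a unique fixed point $m(x,\cH)\in M$.

When both are defined, $V(x,\cH_1)$ and $V(x,\cH_2)$ contain $V(x,\cH_1\cup\cH_2)$. So $m(x)=m(x,\cH)$ is independent of $\cH$. Any two adjacent vertices $x,x'$ are both at distance more than $r_1$ from one of the families $\cH_j$. A point that is $(r_0+1)$-clear from $x$ is $r_0$-clear from $x'$, so $m(x)=m(x')$. Thus $m$ is constant. It is also equivariant, so its value is fixed by $N$.
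\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: B}]
If $G$ splits over a two-ended subgroup then, by separability, some torsion-free subgroup of finite index is an HNN extension over $\Z$. Its completion fixes no vertex of the associated profinite tree. If $G$ does not split, then $\partial G$ has no local cut points by Theorem \ref{thm: Bowditch}. Apply Theorem \ref{thm: D}(2) and Lemmas \ref{lem: modules}(3) and \ref{lem: fixed} to the relevant subgroup of finite index.
\end{proof}

\section{Rigidity in the relative case}\label{sec: relative}

\begin{definition}
Let $A$ be torsion-free, non-cyclic, hyperbolic and virtually special, and let $\cP$ be a finite malnormal family of infinite cyclic subgroups. The pair $(A,\cP)$ is \emph{rigid} if no finite-index subgroup of $A$ splits over a trivial or cyclic group, relative to its intersections with the conjugates of members of $\cP$.
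\end{definition}

Rigid vertex groups in the JSJ tree of a torsion-free, virtually special group give rigid pairs. This is because the tree is shared by all subgroups of finite index, and quasiconvex subgroups are separable. The next proof adapts an argument of Groves and Manning \cite{GM}.

\begin{proposition}\label{prop: relative}
Let $(A,\cP)$ be rigid, and let $\wh A$ act on a profinite tree with procyclic edge stabilizers. If each member of $\cP$ fixes a vertex, then so does $\wh A$.
\end{proposition}
\begin{proof}
An open subgroup fixes at most one vertex, so we may pass to finite index and assume that $\dim H_1(A;\F_2)\ge5$. Take a descending cofinal sequence of deep subgroups $N_n$. Put $K_n=\langle\langle N_n\cap P:P\in\cP\rangle\rangle$ and $A_n=A/K_n$. By Theorem \ref{thm: filling}, the finite subgroups of $A_n$ are cyclic. So its virtually cyclic subgroups are soluble of derived length at most three.

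Suppose that infinitely many $A_n$ split over finite or two-ended subgroups. Rescale the Bass--Serre trees so that a fixed generating set of $A$ has minimal displacement one, and take an ultralimit. Then $A$ acts on a real tree without a fixed point, and the members of $\cP$ are elliptic. Any finitely many commutators of elements that fix an arc fix a common edge in almost all the approximating trees. Hence arc stabilizers are soluble, and so cyclic. By the relative form of Rips' theorem (\cite[\S9]{BF}, \cite[\S9]{GL}), $A$ splits over a trivial or cyclic group relative to $\cP$. This is a contradiction.

Thus, for large $n$, the group $A_n$ has no such splitting, and it maps onto $(\Z/2)^5$. It is not cyclic, so it is infinite and hence one-ended. If it were virtually a surface group, it would be an extension of a finite cyclic group by a non-splitting 2-orbifold group, and so would be generated by four elements. Therefore $\partial A_n$ has no local cut points.

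Let $d:A\to\F[[E]]$ be the cocycle of the action, and put $E_n=\overline{K}_n\backslash E$. Each $P\in\cP$ is null, so the induced cocycle $A\to\F[[E_n]]$ vanishes on $N_n\cap P$, and therefore descends to $A_n$. It is a coboundary, by Theorem \ref{thm: D}(2) and Lemma \ref{lem: modules}(3). Since $E=\varprojlim E_n$, compactness shows that $d$ is a coboundary. This holds for every $p$, so Lemma \ref{lem: fixed} applies.
\end{proof}

To verify the hypothesis on $\cP$, we shall need to delete some of the edges at a rigid vertex. Call the cosets $gP$, for $P\in\cP$, \emph{lines}. For free groups the following lemma is essentially contained in \cite{Wil12}, which builds on \cite{CM}.

\begin{lemma}\label{lem: lines}
Let $(A,\cP)$ be rigid. There is a $k$ such that every non-constant locally constant function $\partial A\to\F$ distinguishes the ends of two distinct lines at distance at most $k$ from each other.
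\end{lemma}
\begin{proof}
If $\cP$ is empty then $\partial A$ is connected. Otherwise, form $D$ by amalgamating $A$ with $P\times\Z/2$ along each $P\in\cP$. A subgroup of index two is the double of $A$ along $\cP$. So $D$ is hyperbolic, by the Bestvina--Feighn combination theorem, and one-ended, by Theorem \ref{thm: ends}. Each line $\ell$ has an associated involution $t_\ell$, and its ends cut off a \emph{branch} of $\partial D$ from $\partial A$. The branches form a null sequence.

We claim that no cut pair of $\partial D$ separates $\partial A$. Each $\partial P$ is a cut pair, so $P$ is elliptic in the JSJ tree of the double. By rigidity, $A$ fixes a vertex. By Theorem \ref{thm: Bowditch}(4), it suffices to show that this vertex is not Fuchsian. The ends of each line are connected through its branch, so in the Fuchsian case no two lines are linked. Then $\cP$ is represented by disjoint simple curves in a compact surface with fundamental group $A$. A finite cover contains an essential simple curve disjoint from their preimages, contrary to rigidity. This proves the claim.

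Suppose that $f_k$ is a counterexample for each $k$. Choose $x_k\in A$ as far from $1$ as possible such that $f_k$ is non-constant on the shadow, seen from $1$, of a ball of fixed large radius about $x_k$. After passing to a subsequence, $x_k^{-1}$ converges to some $\xi\in A\cup\partial A$. By maximality, each point of $\partial A\sm\{\xi\}$ has a neighbourhood on which $x_k^{-1}f_k$ is constant for all large $k$. So a subsequence converges locally uniformly to a locally constant function $f$ on $\partial A\sm\{\xi\}$. It is non-constant, because the translated shadows stay in a compact subset. Among the lines that do not end at $\xi$, it distinguishes the ends of at most one. At most one line ends at $\xi$.

Suppose that $f$ extends to a locally constant function on $\partial A$. There are then distinct lines $\ell$ and $\ell'$ such that $f$ distinguishes the ends of no other line. Extend $f$ to be constant on all the other branches, and invariant under $\langle t_\ell,t_{\ell'}\rangle$. The result is locally constant away from the fixed points of $t_\ell t_{\ell'}$. These points form a cut pair that separates $\partial A$, contrary to the claim.

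Otherwise, $f$ takes two values arbitrarily close to $\xi\in\partial A$. Extend it over a punctured neighbourhood of $\xi$ in $\partial D$, making it constant on branches. This shows that $\partial A$ accumulates on two ends of $\partial D\sm\{\xi\}$. By Theorem \ref{thm: Bowditch}(3), a cut pair again separates $\partial A$.
\end{proof}

\section{JSJ decompositions}\label{sec: JSJ}

We can now show that a procyclic subgroup over which $\wh G$ splits cannot cross the JSJ decomposition.

\begin{proposition}\label{prop: crossing}
Let $G$ be one-ended, torsion-free, hyperbolic and virtually special, with JSJ tree $T$. Let $C\le\wh G$ be procyclic. If $C_p\cong\Z_p$ acts freely on $\wh T$, then $H^1(G;\F[[\wh G/C]])=0$.
\end{proposition}
\begin{proof}
Call a vertex \emph{branching} if it is rigid, or elementary of valence at least three. Each component $\Omega$ of the complement of the branching vertices contains at most one Fuchsian vertex. So its stabilizer $G_\Omega$ is a Fuchsian vertex group or is cyclic, and in either case it is quasiconvex. There are finitely many orbits of such components.

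By Lemma \ref{lem: detect}, for each deep $N$ some edge of $N\backslash T$ detects $C_p$. Let $\Omega$ contain a lift of this edge, and delete $N\Omega$ from $T$. By separability, we may take the corresponding $N$-translates of a coset of the stabilizer to be as far apart in $G$ as we please. Each translate of $\Omega$ meets a given branching vertex along at most one edge. Hence an elementary branching vertex loses at most one edge, and the edges lost by a rigid vertex correspond to lines that are far apart. By Lemma \ref{lem: lines}, the stabilizer in $N$ of a rigid vertex is freely indecomposable relative to its remaining edges. The other surviving vertices lose no edges. By Theorem \ref{thm: ends}(2), the stabilizer in $N$ of each component of $T\sm N\Omega$ is one-ended.

Fix a cocycle from $N$ to $M=\F[[\wh N/(C_p\cap\wh N)]]$. The one-ended groups just constructed are quasiconvex, and lie in the kernel of the crossing homomorphism. By Theorem \ref{thm: D}(1) and Lemma \ref{lem: modules}(1), they are null. So every branching vertex group of $N$ is null.

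Since $C_p$ acts freely on $\wh T$, the closure of every vertex group acts freely on $\wh N/(C_p\cap\wh N)$. In particular, a non-trivial elliptic element has at most one fixed point in $M$. Every elementary vertex is branching or adjacent to a branching vertex. So all elementary vertex groups are null, and hence so are all edge groups.

Let $Q$ be a Fuchsian vertex group of $N$, which we may take to be orientable. Its boundary subgroups are null, so our class restricted to $Q$ comes from $H^1(Q,\partial Q;M)\cong H_1(Q;M)$. This group vanishes, because $M$ is a product of copies of $\F[[\wh Q]]$. So all vertex groups are null. Adjacent ones have the same fixed point, so $N$ is null. Apply Lemma \ref{lem: modules}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Identify $\wh G$ with $\wh H$. The group $H$ is infinite. If it had more than one end, a subgroup of finite index would have an infinite cyclic free factor, and $H^1(H;\F[[\wh H]])$ would be non-zero. So $H$ is one-ended, by Theorem \ref{thm: D}(1). Let $T$ and $T'$ be the JSJ trees of $G$ and $H$. Suppose first that both groups are torsion-free.

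By Theorem \ref{thm: WZ}, no non-trivial element fixes two elementary vertices of $\wh T$. Hence the fixed set of a non-trivial elliptic subgroup is either a single non-elementary vertex, or a subtree of the star of an elementary vertex that contains its centre. In both cases, the normalizer of the subgroup is elliptic. The same holds for $\wh T'$.

Let $g\neq1$ lie in an elementary or Fuchsian vertex group of $G$. We claim that $g$ is elliptic in $\wh T'$. Some finite-index normal subgroup $N\le G$ is an HNN extension over a cyclic group commensurable with $\langle g\rangle$. This follows from separability, since every closed curve on a surface has an elevation that is simple in some finite cover \cite{Scott}. Let $C\cong\wh\Z$ be the closure of this cyclic group. The splitting defines a class in $H^1(N;\F[[\wh N/C]])$, which is non-zero because its image in $H^1(N;\F)$ is. Now apply Proposition \ref{prop: crossing} to $H\cap\wh N$, whose JSJ tree is $T'$. It shows that a non-trivial subgroup of $C_p$ is elliptic in $\wh T'$. Since $g$ centralizes this subgroup, the claim follows.

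By the claim and Lemma \ref{lem: fixed}, the closure of each Fuchsian vertex group of $G$ fixes a vertex of $\wh T'$. By the claim and Proposition \ref{prop: relative}, so does the closure of each rigid vertex group. The same holds with the roles of $G$ and $H$ reversed.

A subgroup that is not procyclic fixes at most one vertex in either tree, and that vertex is non-elementary. We therefore obtain mutually inverse equivariant bijections between the non-elementary vertices of $\wh T$ and $\wh T'$. Two such vertices have a non-trivial common stabilizer exactly when they are adjacent to a common elementary vertex. So the elementary vertices correspond to the maximal sets of two or more vertices that are pairwise related in this way. The bijection thus extends to an equivariant isomorphism $\wh T\to\wh T'$. It is continuous, because there are finitely many orbits. It is also the only equivariant isomorphism.

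The stabilizer of a Fuchsian vertex has an open subgroup that acts on a profinite tree without a fixed vertex, with procyclic edge stabilizers and elliptic boundary subgroups. By Proposition \ref{prop: relative}, the stabilizer of a rigid vertex does not. So the isomorphism preserves types.

In general, choose an open normal subgroup of $\wh G$ that meets both $G$ and $H$ in torsion-free groups. These groups have the same profinite JSJ trees as $G$ and $H$. The isomorphism constructed for them is unique, and hence $\wh G$-equivariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: C}]
The cyclic case is clear. A non-trivial free product of torsion-free hyperbolic groups has infinite outer automorphism group. By Theorem \ref{thm: A}, we may therefore assume that both groups are one-ended.

By \cite{Levitt}, $\mathrm{Out}(G)$ is then finite if and only if two conditions hold: each elementary vertex has valence one in $G\backslash T$, and each surface in the decomposition has finite mapping class group. The only such surfaces are the pair of pants and the projective plane with two holes. They are characterized by having a free fundamental group of rank two and at least two boundary components. Theorem \ref{thm: A} shows that both conditions are determined by $\wh G$.
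\end{proof}

\end{document}
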